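# Isomorphism of Graphs with an Excluded Minor is in Log-Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graph isomorphism can be decided in log-space for planar graphs, for graphs of bounded genus, for graphs of bounded treewidth, and for graphs that exclude $K_5$ or $K_{3,3}$ as a minor. We show that it can be decided in log-space for the graphs that exclude any fixed minor. This covers all of these classes, matches the known lower bound, and answers the isomorphism part of a question of Elberfeld and Schweitzer.

The algorithm decomposes the graph into a tree of parts, each consisting of one flat region and a remainder of bounded treewidth. We find the faces of the region in log-space without computing the structure given by the graph minor structure theorem. We then show that the region has so few possible images that a recursion in the style of Lindell can try them all.

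## 1 Introduction

The complexity of graph isomorphism is open. The problem is hard for $\mathsf{DET}$ [Tor04], and the best algorithm takes quasipolynomial time [Bab16]. On several restricted classes, however, the two bounds meet at log-space.

Lindell [Lin92] canonized trees in log-space, and tree isomorphism is hard for $\mathsf L$ [JKMT03]. Datta, Limaye, Nimbhorkar, Thierauf and Wagner [DLN+08] extended the upper bound to planar graphs. It was then extended to $K_5$-minor-free and $K_{3,3}$-minor-free graphs [DNTW09], to bounded genus by Elberfeld and Kawarabayashi [EK14], and to bounded treewidth by Elberfeld and Schweitzer [ES17]. The last paper asks whether these results hold for every class that excludes a minor.

For such classes, polynomial time is due to Ponomarenko [Pon91]. The dependence on the excluded minor was improved in [GNW20] and [LPPS22]. To our knowledge, no polylogarithmic space bound was known.

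**Theorem 1.1.** *For every graph $H$, isomorphism of $H$-minor-free graphs is in $\mathsf L$.*

The problem is therefore $\mathsf L$-complete whenever $H$ contains a cycle. Unlike the earlier log-space algorithms, ours does not compute a canon. It has the following steps.

1. Decompose the graph along small separators so that each part contains at most one tangle (Section 5.1).
2. In each part, delete a few vertices and pass to a 3-connected minor (Section 5.2).
3. Compute the faces of this minor that are surrounded by many planar layers (Section 4). They form a region whose removal leaves bounded treewidth (Sections 5.3 and 7.1).
4. List the possible images of the region in the other graph. The list is short when the part has large children (Section 7.2).
5. For each image, compare the remainders and the children recursively (Sections 6 and 7.3).

The main obstacle is the presence of vortices. Faces can be long, and a path found by a log-space algorithm may cross a vortex many times. We use the fact that, among sufficiently many disjoint paths, most cannot do so. The resulting set of faces depends on the order of the input, so the recursion must also work with choices that are not invariant.

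Several ideas come from earlier work. The separation of a rigid surface part from a remainder of bounded treewidth appears in [Gro17] and [LPPS22]. Bounding the number of choices in terms of the sizes of the children is the method of [DLN+08] and [ES17]. The distinction between major and minor apex vertices follows [DT14].

## 2 Preliminaries

We fix $h$ and assume that the input graphs have no $K_h$-minor. We also assume that they are connected, adding a universal vertex and increasing $h$ if necessary. *Constant* and *bounded* refer to numbers that depend only on $h$. A construction is *invariant* if it commutes with isomorphisms. We write $N(Y)$ for the set of neighbours of $Y$ outside $Y$. The function $|N(Y)|$ is submodular.

We use log-space algorithms for reachability and spanning trees [Rei08], planar embedding [AM04], testing bounded treewidth [EJT10], and isomorphism of coloured graphs of bounded treewidth [ES17]. To *guess* a bounded number of vertices means to try all possibilities. The next lemma uses bridges in the manner of [KS91].

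**Lemma 2.1.** *For fixed $k$, one can compute in log-space $k$ disjoint paths between two vertex sets, if they exist.*

**Proof.** Add vertices $s,t$ adjacent to the two sets, and suppose that $j<k$ internally disjoint $s$–$t$ paths are known. Keep a pointer on each path, initially at the neighbour of $s$. A vertex is *behind* if it precedes the pointer of its path.

Repeatedly take the first bridge of the union of the paths that is attached both behind and beyond a pointer. Advance every pointer to the last attachment of this bridge, if that is further on. No bridge is taken twice. If we never take a bridge attached to $t$, the pointers separate $s$ from $t$.

Otherwise trace the process back, rerunning it as needed. From the current bridge go to an attachment $y$ that was behind. If $y\ne s$, find the step that first left $y$ behind, follow the path to the position its pointer received in that step, and continue with the bridge of that step. This gives an $s$–$t$ walk through distinct bridges that traverses edge-disjoint segments of the old paths backwards. Augmenting along it gives $j+1$ paths. ∎

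**Tangles.** Let $U$ be a set of $3k$ vertices. Suppose that for every set $S$ of fewer than $k$ vertices, a component $\tau(S)$ of $G-S$ contains more than $2k$ vertices of $U$. We call the function $\tau$ a *tangle of order $k$*. It is a tangle in the sense of Robertson and Seymour, and we need no others. For fixed $k$, tangles can be enumerated and compared in log-space.

Let $|N(Y)|<k$. We say that $\tau$ *lives in* $Y$ if $\tau(N(Y))\subseteq Y$. Otherwise $Y$ is *small*. A union of two small sets is small if it has fewer than $k$ neighbours.

**Meshes.** A *mesh* is a subdivided wall. It consists of disjoint *rows* and disjoint *columns*, which meet in the order of a grid, each intersection being a path with at least one edge. The cycles between consecutive rows and columns are its *bricks*. Its *size* is the smaller of the numbers of rows and columns. In a *cylindrical* mesh the rows are cycles. We use three facts.

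- **(M1)** Let $|N(Y)|=c$ be less than the size of a mesh. Either $Y\cup N(Y)$ meets at most $c$ rows and $c$ columns, or $Y$ contains all but $c$ rows and all but $c$ columns.
- **(M2)** Large treewidth forces a large mesh [RS86]. A mesh of size $3k$ defines a tangle of order $k$, with $U$ on its diagonal.
- **(M3)** If a plane annulus has many disjoint cycles around it and many disjoint paths across it, it contains a large cylindrical mesh whose rows go around it [GT12].

For a tangle $\sigma$, a mesh is a *$\sigma$-mesh* if no row lies in a small set that has fewer neighbours than the size of the mesh. Submeshes inherit this property.

A set of $k$ mesh vertices is *$k$-scattered* if they are pairwise at least $k$ rows apart and at least $k$ rows and columns from the boundary. A *$k$-fan* from $u$ consists of paths from $u$ to a $k$-scattered set that are otherwise disjoint from each other and from the mesh.

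**Near-embeddings.** An *$\alpha$-near-embedding* of $G$ has a set $A$ of at most $\alpha$ *apices* and a surface $\Sigma$ of Euler genus at most $\alpha$. It writes $G-A$ as the union of a graph drawn in $\Sigma$, some *flaps*, and at most $\alpha$ disjoint *vortices*.

Each flap and vortex has its own empty disc in $\Sigma$, and meets the rest of $G-A$ only in drawn vertices on the boundary of that disc. A flap has at most three such vertices. A vortex with boundary vertices $w_1,\dots,w_n$, in this order, has a path decomposition $X_1,\dots,X_n$ with $w_i\in X_i$ and $|X_i\cap X_{i+1}|\le\alpha$.

A *cell* is the set of non-boundary vertices of a flap, or a set $X_i\setminus(X_{i-1}\cup X_{i+1}\cup\{w_i\})$. It has at most $c_0=3\alpha+3$ neighbours. The *frame* arises by deleting the cells and turning their neighbourhoods into cliques. The near-embedding *captures* $\sigma$ if all cells are small. In that case we put the components of $G-A$ other than $\sigma(A)$ into a flap without boundary vertices.

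**Theorem 2.2** ([RS03]; see [DKMW12, Theorem 1]). *There are constants $\alpha,\theta$ such that every tangle of order at least $\theta$ in a $K_h$-minor-free graph is captured by an $\alpha$-near-embedding.*

**Theorem 2.3** ([JW13]). *For every $a$ there is a $t$ such that no graph with an $a$-near-embedding without flaps, whose sets $X_i$ have size at most $a$, has a $K_t$-minor.*

**Theorem 2.4** ([GNW20]). *There is a constant $t_h$ with the following property. Let a group of automorphisms of a $K_h$-minor-free graph $G$ fix each vertex of $D$, and let all its other orbits have more than $t_h$ elements. Then every component of $G-D$ has fewer than $h$ neighbours.*

In [GNW20] this is proved for every set $D$ that is closed under colour refinement and the splitting of classes of size at most $t_h$. Our form follows because colour refinement never splits an orbit.

## 3 Meshes in Near-Embedded Graphs

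In this section $G$ is $K_h$-minor-free and has an $\alpha$-near-embedding. The constants may depend on $\alpha$.

**Lemma 3.1.** *There is a constant $c_1$ with the following property. Let $U$ be the set of frame vertices on one face or in one vortex. Then no mesh has a $c_1$-scattered set that is joined to $U$ by disjoint paths with no further vertices on the mesh.*

**Proof.** Suppose there are such paths, and order their ends in $U$ around the face or along the vortex. By the Erdős–Szekeres theorem, we can keep many paths for which this order agrees with the order of the rows, or with its reverse. Add edges between the first and second end, the third and fourth, and so on.

The new edges can be drawn in the face, or added to the vortex while increasing the sets $X_i$ of the frame by a bounded amount. The new graph is a clique-sum of this extended frame and of cells with their neighbourhoods completed. By Theorem 2.3 it has no $K_t$-minor, for a constant $t$ independent of $c_1$.

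On the other hand, each new edge gives a jump between two consecutive scattered vertices. Route $t$ disjoint paths from the top of the mesh to the bottom, shifting them along rows as needed. A path can enter a jump and come out on the other side of a neighbouring path. Thus $\binom t2$ jumps reverse the order of the paths. Any two paths are then neighbours somewhere and can be joined along a row. This gives a $K_t$-minor (compare [KTW18]), a contradiction. ∎

Consider a mesh that avoids apices and vortices and has no row in a cell. We trace it in $\Sigma$ by drawing its passage through each flap in the disc of that flap. It is *flat* if each brick bounds a disc that contains no vortex and no other part of the mesh. The part of $G-A$ in these discs, including flaps, is its *compass*.

**Lemma 3.2.** *There is a constant $c_2>c_0$ such that the following holds for every mesh $M$ with no row in a cell.*

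*(a) Every vertex with a $c_2$-fan to $M$ is an apex.*

*(b) If the size of $M$ is large enough in terms of $t$, then some $t$ consecutive rows form a flat mesh after $c_2$ columns are removed on each side. If $M$ is cylindrical, no columns need be removed.*

**Proof.** (a) Let $u\notin A$ have a large fan. It cannot lie in a cell, since by (M1) most paths would have to leave the cell through its $c_0$ neighbours. Follow each path to its first frame vertex after $u$. If the path ends in a cell before that, continue along a row or column. By (M1), this moves its end by at most $c_0$ rows and columns.

Discard the boundedly many paths that reach an apex or return to $u$. The vertices reached by the others are adjacent to $u$ in the frame. Hence they lie in the vortex of $u$, or on the face created by deleting $u$ from the drawing. After making $u$ an apex, this contradicts Lemma 3.1.

(b) A mesh vertex in a cell of a vortex can be moved in the same way to a frame vertex of that vortex or to an apex. By Lemma 3.1, the apices and the vortex vertices away from the sides therefore occupy boundedly many rows. Take a long run of other rows.

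Consider pairwise distant inner bricks of this run that violate flatness. The rest of the run is connected and attached to all of them. At most $\alpha$ of them fail to bound a disc that avoids this rest [Die17, Lemma B.6], and at most $\alpha$ bound such a disc containing a vortex. So the violating bricks also occupy boundedly many rows, and we can avoid them.

For a cylindrical mesh, apply the argument about vortices to two overlapping ordinary meshes that cover it. ∎

## 4 Computing Faces

In this section $G$ is 3-connected and $K_h$-minor-free. An *$r$-nest* is a subgraph $\mathcal N$ drawn in a closed disc, with disjoint cycles $C_1,\dots,C_r$, called *rings*. Each ring encloses the previous one, and $C_r$ bounds the disc. Every vertex of $\mathcal N-C_r$ must have all its edges in $\mathcal N$. A cycle is *$r$-deep* if it bounds a face inside $C_1$ in some $r$-nest. We prove the following theorem.

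**Theorem 4.1.** *For every $r$ there are a number $R=R(r)$ and a log-space algorithm that lists a set of $r$-deep cycles containing all $R$-deep cycles.*

Two standard consequences of 3-connectivity will be used.

- **(N1)** A cycle in $\mathcal N-C_r$ bounds a face if and only if it is induced and its removal leaves $G$ connected.
- **(N2)** If $|N(Y)|\le3$ and $Y\cup N(Y)$ lies strictly inside a ring, then $Y$ is *drawable*: $G[Y\cup N(Y)]$ can be drawn in a disc with $N(Y)$ on the boundary.

For (N2), note that the component of $G-N(Y)$ containing the ring is adjacent to all of $N(Y)$.

### 4.1 Nests and near-embeddings

**Lemma 4.2.** *There is a constant $\beta$ such that for every $m$ and every $(m+\beta)$-nest, $G$ has a $\beta$-near-embedding in which the disc of $C_m$ is drawn as in the nest. This disc contains no flap, no vortex and no neighbour of an apex.*

**Proof.** Let $c$ be a large constant and let $\beta$ be much larger. Suppose first that fewer than $c$ vertices separate $C_{m+2}$ from $C_{m+\beta}$. They can be chosen between these rings. Make them the apices, draw the inner component on the sphere, and put everything else into one flap.

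Otherwise, Menger's theorem and (M3) give a large cylindrical mesh between the two rings. Apply Theorem 2.2 to its tangle. By Lemma 3.2(b), many consecutive rows form a flat annulus. Among them choose a long run such that the part of the nest between its first and last row contains no apex. Let $C$ be the middle row of the run.

Everything drawn near $C$ in the annulus is connected to the mesh without crossing a row. So it belongs to this part of the nest and has no apex as a neighbour. The flaps near $C$ are drawable by (M1) and (N2), and we draw them.

Now let $F$ be a face of the nest that meets $C$. It lies in the annulus and misses some column, so it bounds a disc there. That disc is empty by (N1). Hence the nest and the near-embedding have the same faces along $C$, and they agree on which edges leave $C$ on which side.

Cut $\Sigma$ along $C$. Delete from the near-embedding everything that the nest has strictly inside $C$, and glue the disc of the nest to the inner side of $C$. Cap the other hole, and take a connected sum if the surface has become disconnected. The genus does not increase. ∎

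**Lemma 4.3.** *There is a constant $r_0$ with the following property. If $F$ is a face inside the first ring of an $r_0$-nest $\mathcal N$, then every $r_0$-deep cycle that meets $F$ is a face of $\mathcal N$. In particular, two distinct vertices lie on at most two common $r_0$-deep cycles.*

**Proof.** Write $r=r_0$. Let $F'$ meet $F$ and be a face inside the first ring of an $r$-nest $\mathcal N'$. If $F'$ avoids $C_r$, we are done by (N1). So assume that it meets all rings of $\mathcal N$. Let $c$ be a large constant and let $r$ be much larger.

If there are $c$ disjoint paths from $C_3$ to $C_{r-2}$, then $F'$ meets all rows of a large cylindrical mesh. It therefore contains a large scattered set of an ordinary mesh. By Lemma 4.2, $F'$ is a face in a $\beta$-near-embedding. This contradicts Lemma 3.1.

So a set $S$ of fewer than $c$ vertices between these rings separates them. Let $I$ be the subgraph in the closed disc of $C_2$. Let $O$ consist of $C_{r-1}$ and everything outside it. Both are connected and meet $F'$, and they lie in different components of $G-S$. One of the rings of $\mathcal N'$ numbered $2,\dots,c+1$ avoids $S$. It misses $I$ or $O$, and that subgraph lies inside it.

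If $I$ lies inside, then by (N1) all faces of $\mathcal N$ at a vertex of $F\cap F'$ are faces of $\mathcal N'$. So $F'$ is one of them.

If $O$ lies inside, then $O$ is planar. The bridges of $C_{r-1}$ in $O$ do not overlap, as the drawing of $\mathcal N$ shows. They can therefore all be drawn outside $C_{r-1}$, and $G$ is planar. Then $F'$ and the inner faces of $\mathcal N$ are faces of the unique embedding of $G$, which gives the claim.

Finally, three faces of a nest through two common vertices would contradict 3-connectivity. ∎

### 4.2 The algorithm

**Proof of Theorem 4.1.** The algorithm guesses a bounded number of vertices and uses them to produce an induced subgraph $P$. If $P$ is planar, it computes an embedding. For each face $F$ and each choice of outer face, it computes the *tight rings* $T_0=F,T_1,\dots,T_r$. Here $T_{i+1}$ is the outer boundary of the union of the disc of $T_i$ and the faces that meet it. The algorithm outputs $F$ if $T_1,\dots,T_r$ are the rings of a nest of $G$. Thus only $r$-deep cycles are listed.

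Let $F$ be $R$-deep and put $\rho=r+2$. We describe guesses for which $P$ is planar and contains the disc of $T_\rho$, formed in the nest of $F$. This suffices. The faces inside $T_{\rho-1}$ are then induced and non-separating in $P$, so they are faces in every embedding of $P$.

Choose $\ell$ large in terms of $\rho$ and $\beta$, then $m$ large in terms of $\ell$, and put $R=m+6+\beta$. Take the near-embedding of Lemma 4.2 for the ring $C_{m+6}$. The disc $\Delta$ of $T_m$ lies within $C_{m+1}$. The algorithm does not know this near-embedding; we use it only to specify the guesses.

**Removing apices and flaps.** Guess the apex set $A$ and pass to the component of $G-A$ containing $F$. Guess one vertex on each of $C_{m+2},\dots,C_{m+5}$. For every set $S$ of at most three vertices, let $Y_S$ be the union of the components that remain after deleting $S$ and contain none of these four vertices. Delete all sets $Y_S$ that are not drawable, and let $G_1$ be the component of $F$.

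The disc $\Delta$ survives. Indeed, $Y_S\cup N(Y_S)$ misses one of the four rings. If $Y_S$ meets $\Delta$, then one of its components lies inside that ring and has all three vertices of $S$ as neighbours. Hence all of $Y_S$ lies inside, and it is drawable by (N2).

The cell of every flap is contained in some $Y_S$, so it has been deleted or can be drawn. Thus $G_1$ has a near-embedding without apices and flaps.

**Cutting the surface open.** Compute a spanning tree of $G_1$, rooted in $\Delta$. Call $\Delta$ and the vortex discs *holes*. From each drawn vertex outside $\Delta$, follow the tree towards its root up to the first vertex on a hole. These paths are drawn in $\Sigma$ and form a forest.

By the tree–cotree decomposition, there are at most $2\beta$ arcs with the following properties. Each is an edge or a curve through a face, with both ends at vertices. Removing the holes, the arcs, and the forest paths from their ends leaves an open disc. Let $\Xi$ be the union of the arcs and these paths. Its vertex set is the union of at most $4\beta$ tree paths, so it can be guessed. If $\Xi$ is empty, then $G_1$ is planar and we take $P=G_1$.

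From each end of $\Xi$ on $T_m$, draw a curve into $F$ that meets $G_1$ in exactly one vertex of each tight ring. Let curves merge when they meet, so that they form a tree $\Theta$. It contains boundedly many vertices, which we guess. Removing $\Theta$ in place of $\Delta$ still leaves an open disc $D$.

The tree $\Theta$ has at most $4\beta$ leaves. So there are $\ell$ consecutive tight rings outside $T_\rho$ across which it does not branch. It cuts each of them into the same number $q\le4\beta$ of arcs. These form $q$ families of $\ell$ parallel paths. Each family cuts off a *corner* of $D$, whose boundary on $\partial D$ consists only of parts of $\Theta$.

Delete the vertices of $\Xi$ and $\Theta$. At each vortex vertex $w_i$ on $\Xi$, also guess and delete $X_{i-1}\cap X_i$ and $X_i\cap X_{i+1}$. What remains is drawn in $D$, apart from at most $5\beta$ vortex parts, each attached along one interval of $\partial D$.

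**Enclosing the face.** Fix a corner, and guess the first and last edges of the $\ell$ arcs in its family. Subdivide these edges to obtain $\ell$ left terminals and $\ell$ right terminals. The arcs link them disjointly in the remaining graph, so Lemma 2.1 returns some $\ell$ disjoint paths between them.

At most $5\beta(2\beta+2)$ of these paths meet a vortex. To see this, consider the paths whose first vortex vertex lies in one given part. Their initial segments are disjoint curves from the left side of the corner to one interval of $\partial D$. The two extreme segments enclose all the others and no right terminal. Every enclosed path must therefore pass through one of two sets $X_i\cap X_{i+1}$.

The other paths are parallel curves across the corner. Suppose one of them meets $T_\rho$. From that vertex, a curve through at most $\rho+1$ vertices leads to $\Theta$ within the disc of $T_\rho$. This curve crosses all the parallel paths on one side of the given path. Hence a path with more than $\rho+1$ others on each side avoids the disc of $T_\rho$. Guess such a path for every corner.

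Return to $G_1$. Delete the chosen paths and the vertices of $\Theta$ outside the disc of $T_\rho$, and let $P$ be the component of $F$. It contains that disc.

A component of $P-\Theta$ is attached to some corner and crosses no chosen path. So it lies in the part of $D$ cut off by the path of that corner. This part contains no vortex vertex and touches $\partial D$ only at that corner. Gluing copies of the $q$ parts along $\Theta$ gives a disc in which $P$ is drawn. Thus $P$ is planar. ∎

## 5 Decomposition of Minor-Free Graphs

From now on $\alpha,c_0,c_2$ are the constants belonging to Theorem 2.2. Tangles of $G$ have order $K$, a large constant that is fixed in Lemma 5.3.

### 5.1 The tree of tangles

The choice of separators by their crossing numbers in the next proof is adapted from [CK24].

**Lemma 5.1.** *One can compute in log-space an invariant family $\mathcal L$ of connected vertex sets, each with fewer than $K$ neighbours, with the following properties.*

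1. *Two members are nested, or they are disjoint and non-adjacent.*
2. *For any two tangles, there is a member in which exactly one of them lives.*
3. *For each $Y\in\mathcal L$ there are tangles $\tau_1,\tau_2$ such that $\tau_2$ lives in $Y$, $\tau_1$ does not, and no set with fewer neighbours has this property.*

**Proof.** Call $S$ *efficient* for $\tau_1,\tau_2$ if $\tau_1(S)\ne\tau_2(S)$ and $|S|$ is minimum. Both components then have neighbourhood $S$.

An efficient set $T$ *crosses* $S$ if it meets two components of $G-S$. In that case $S$ meets every component of $G-T$ with neighbourhood $T$. So crossing is symmetric, and $T$ meets both $\tau_1(S)$ and $\tau_2(S)$. Let $x(S)$ be the number of efficient sets that cross $S$. For each pair of tangles, select all its efficient sets with minimum $x(S)$.

We claim that selected sets do not cross. Suppose that $S$, selected for $\tau_1,\tau_2$, crosses $T$, selected for $\tau_3,\tau_4$. Split the components of $G-S$ into two sides that separate $\tau_1$ from $\tau_2$, and do likewise for $T$. This gives four quadrants, each with its corner separator. The sizes of opposite corner separators add up to $|S|+|T|$. Each $\tau_i$ points to one quadrant. The corner separator of that quadrant separates $\tau_i$ from its partner, or has size at least $K$. So its size is at least $|S|$ for $i=1,2$, and at least $|T|$ for $i=3,4$.

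A set that meets both sides of a corner separation meets both sides of $S$ or of $T$. If it does so for two opposite corners, it does so for both $S$ and $T$. Moreover, $S$ crosses $T$ but meets no quadrant. Hence, if two opposite corner separators are efficient for the tangles pointing to them, their $x$-values add up to less than $x(S)+x(T)$.

Suppose that the quadrant of $\tau_1$ or $\tau_2$ is opposite to that of $\tau_3$ or $\tau_4$. Both corner separators are then efficient, which contradicts the selection. Otherwise the two pairs occupy the two diagonals. Then $|S|=|T|$, all four corner separators are efficient, and adding the two inequalities gives the same contradiction.

Put $\tau_2(S)$ into $\mathcal L$ whenever $S$ is selected for $\tau_1,\tau_2$ and $|\tau_2(S)|\le|\tau_1(S)|$. Properties 2 and 3 are immediate.

For property 1, let $Y=\tau_2(S)$ and $Y'=\tau_4(T)$ be members. If $T$ misses $Y$ or $S$ misses $Y'$, the property holds by connectivity. Otherwise, since $S$ and $T$ do not cross, $\tau_1(S)\subsetneq Y'$ and $\tau_3(T)\subsetneq Y$. This gives $|Y|<|Y'|<|Y|$. ∎

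The *children* of $Y\in\mathcal L\cup\{V(G)\}$ are the maximal members properly contained in $Y$. Its *bag* $B$ is $Y\cup N(Y)$ minus the children. This is an invariant rooted tree decomposition with adhesion sets $N(Y)$. At most one tangle lives in $Y$ but in none of its children; we call it *the tangle of $Y$*.

### 5.2 The 3-connected minor of a tangle

Fix a tangle $\sigma$ and a set $A$ of at most $\alpha$ vertices, and put $J=G-A$. In this subsection, neighbours are counted in $J$. The construction is a variant of the one in [Gro16].

Let $V_3$ be the set of vertices that lie in no small set with at most two neighbours. Each component of $J-V_3$ has at most two neighbours; if it has two, join them by an edge. The resulting graph $J_3$ on $V_3$ is the 3-connected component of $J$ in which $\sigma$ lives. A subset of $V_3$ is called small if it is small together with the adjacent components of $J-V_3$.

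A *blob* is a maximal small subset of $V_3$ with three neighbours in $J_3$. Replace each blob by one vertex, and then suppress the vertices of degree two. Call the result $J^*$.

A *piece* is a blob together with the adjacent components of $J-V_3$. The union of all components of $J-V_3$ that have the same two neighbours, neither in a blob, is also a piece.

**Lemma 5.2.** *Blobs are disjoint, and $J^*$ is a 3-connected minor of $J$. Every suppressed vertex lies between two blobs. A small set that contains a piece $P$ and a neighbour of $P$ has more neighbours than $P$.*

**Proof.** If two blobs met, their intersection would have at least three neighbours. By submodularity their union would have at most three, contrary to maximality. The union would also have at most three neighbours if one blob had two neighbours in the other. So each blob becomes a vertex of degree three. Each component of a blob is adjacent to all three neighbours, so the result is a minor.

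Consider a minimal separator of size at most two before suppression. For each blob in it, one side contains only one of its neighbours. Replace the blob in the separator by that neighbour in $J_3$, and move the blob to the other side. If the separator consists of two adjacent blobs, move both to the same side.

Since $J_3$ is 3-connected, this exhausts one side, which therefore consisted of the replacing vertices. Unless it is a single vertex adjacent to two blobs, one of its vertices could be added to a blob. These two blobs are not adjacent and share no second such vertex, again by maximality. Hence suppression gives a simple 3-connected graph.

The last statement is the maximality of blobs or, for the second kind of piece, the definition of $V_3$. ∎

The construction is invariant given $\sigma$ and $A$, and computable in log-space. Let $\pi$ send each vertex of $\sigma(A)$ to the vertex or edge of $J^*$ into which it is absorbed. A set with at most three neighbours contains at most one branch vertex from the interior of a $\sigma$-mesh. So, away from its boundary, the image of a $\sigma$-mesh contains a mesh with the same rows and columns.

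A *junction* is a vertex of $J^*$ that does not represent a blob, or a neighbour of a blob in $J_3$. Junctions have *names* in $J^*$: in the first case the vertex itself, in the second the blob together with an incident edge. A piece is named by its blob or its edge. A name determines its junction or piece.

### 5.3 The main region

Put $R=R(r_0)$ and $R'=R(R)$, and apply Theorem 4.1 with parameter $R$ to $J^*$. A *region* is the union of a maximal set of listed cycles that is connected through shared edges. A subgraph of $J$ *lies over* a region $\mathcal R$ if $\pi$ maps it into $\mathcal R$ and all edges of $J^*$ adjacent to its image belong to $\mathcal R$.

**Lemma 5.3.** *There are constants $K$ and $w$ such that every tangle $\sigma$ of order $K$ has a set $A$ of at most $\alpha$ vertices and a region $\mathcal R$ of $J^*$ with the following properties.*

*(a) Every $\sigma$-mesh of size $w$ has $4c_0$ consecutive rows and columns that form a submesh over $\mathcal R$.*

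*(b) Every $u\in A$ has a $2c_2$-fan to a $\sigma$-mesh such that the mesh and the fan, apart from $u$, lie over $\mathcal R$.*

**Proof.** Fix a near-embedding that captures $\sigma$, with apex set $A_0$.

**Choice of $A$.** An apex is *$k$-major* if it has a $k$-fan, through the compass, to some flat $\sigma$-mesh. Take constants $k_0<\dots<k_{\alpha+1}$, each very large compared with its predecessor, and take $K$ larger than all constants in this proof. The sets of $k_j$-major apices decrease with $j$, so they coincide for some consecutive values $k=k_j$ and $k'=k_{j+1}$. Let $A$ be this set.

A *patch* is a flat $\sigma$-mesh whose compass has no neighbour in $A_0\setminus A$. In any flat $\sigma$-mesh, the neighbours of $A_0\setminus A$ that are at least $k+2$ columns from the sides occupy $O(\alpha k^2)$ rows. Otherwise one of these apices would be $k$-major. Together with Lemma 3.2(b), this gives:

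> (∗) If the size of a $\sigma$-mesh is large enough in terms of $k$ and $t$, then some $t$ consecutive rows form a patch after $c_2+k+2$ columns are removed on each side.

**Each patch determines a region.** In $J$, the compass of a patch is attached to the rest only along its perimeter. The cell of each flap in it is small and has at most three neighbours in $J$. Its vertices in $V_3$ therefore lie in one blob, and it contributes at most one vertex to $J^*$. Thus the image of the compass is a minor of the plane graph obtained by replacing each flap by a $K_4$.

The perimeters of nested submeshes give the rings of a nest in $J^*$. Define the *centre* of the patch by removing $4R'+4c_0$ rows and columns on every side. All faces at the image of the compass of the centre are $R'$-deep, so they are listed. They are connected through shared edges. Hence this compass lies over one region. Centres that share a vertex lie over the same region.

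**All large patches determine the same region.** Let $m$ be large in terms of $k$ and $R'$. Take two patches whose centres contain meshes $M_1,M_2$ of size $m$, each surrounded within the centre by $m$ further nested perimeters. If the discs of the outermost perimeters meet, we are done. So assume that they are disjoint.

We claim that $G-A_0$ has $m$ disjoint paths from the right ends of the rows of $M_1$ to the left ends of the rows of $M_2$, otherwise avoiding both meshes. Let $|S|<m$. For each $M_i$, the set $S$ misses a surrounding perimeter, and it misses a row together with its extension to that perimeter. Both perimeters lie in $\sigma(S\cup A_0)$. A shortest path between them in that component enters neither disc. So $S$ is not a separator, and Menger's theorem proves the claim.

At least $\sqrt m$ of the paths preserve or reverse the order of the rows. With their rows, and the columns of $M_1$ and $M_2$, they form a $\sigma$-mesh. By (∗), it contains a patch whose centre meets both $M_1$ and $M_2$. The two regions are therefore equal. Call this common region $\mathcal R$.

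Property (a) now follows from (∗). For (b), take a $k'$-fan from $u$ to a flat $\sigma$-mesh. Away from the sides, $A_0\setminus A$ has neighbours in only $O(\alpha k^2)$ rows. Since $k'$ is large, a long run of the other rows forms a patch whose centre receives a $2c_2$-fan from $u$. ∎

## 6 A Recursion Scheme

An *instance* is a graph with coloured vertices and edges, in which some pairwise non-adjacent vertices of bounded degree are marked as *stubs*. A stub stands for a subproblem and has a positive integer weight, given in unary. Other vertices have weight 1, and $\omega$ denotes the total weight. The *torso* arises by deleting the stubs and turning their neighbourhoods into cliques.

When two instances are compared, an oracle gives an equivalence relation on their stubs, each taken with an ordering of its neighbours. Equivalent stubs have equal weight. Permuting both orderings in the same way preserves equivalence. A *match* is an isomorphism that maps every stub, with its ordering, to an equivalent one.

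A log-space algorithm is *economical* if, after a query about stubs of weight $x$, it can resume from these stubs and $O(1+\log(\omega/x))$ further bits.

### 6.1 Recursion along a tree decomposition

Consider a rooted tree decomposition of the torso with bounded adhesion. Assign each stub to the highest bag containing its neighbourhood. The *weight* of a node is the total weight of what occurs only in its subtree. We discard nodes of weight zero.

The *bag instance* of a node consists of its bag, its stubs, and a new stub for each child. The new stub has the weight of the child and is adjacent to the child's adhesion set.

**Lemma 6.1.** *Suppose that such a decomposition is invariant and computable in log-space. Suppose also that an economical algorithm compares two bag instances, with a prescribed bijection between the adhesion sets to their parents. It accepts only if a match exists, and it accepts whenever a match is induced by a match of the whole instances. Then matches of the whole instances can be decided economically.*

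**Proof.** For nodes $t,t'$ of equal weight $\omega$, we compute a table of bijections between their adhesion sets. Every entry will extend to a match of the parts below $t$ and $t'$. Every match of the whole instances that sends $t$ to $t'$ will contribute its restriction. The table has constant size, and at the roots it gives the answer.

If $t$ has a child of weight greater than $\omega/2$, then $t'$ must have one of the same weight. We compute the table for this pair first, storing nothing. For each entry, we declare the two large stubs equivalent through that entry. We then run the given algorithm for each bijection of the adhesion sets of $t$ and $t'$.

Queries about original stubs are passed to the oracle. For a query about children of weight $x\le\omega/2$, consider the bipartite graph on the children of $t$ and $t'$ of weight $x$, with ordered adhesion sets. Its edges are given by the recursively computed tables. We answer by testing connectivity in this graph. This is an equivalence relation, connected children have matching parts, and pairs related by a match of the whole instances are adjacent. Both properties of the table follow by induction.

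The bipartite graph has $O(\omega/x)$ vertices. So the suspended algorithm, the connectivity test and the indices of the children need $O(\log(\omega/x))$ bits. These terms telescope along the recursion.

We keep only the current pair of nodes, since every earlier pair can be recomputed. To do so, walk from the root towards one of the current nodes. A step to a large child determines the step on the other side, and the indices for every other step are on the stack. In particular, a queried original stub and the stack determine the whole state. The algorithm is therefore economical. ∎

### 6.2 Bounded treewidth

We use the following results of [ES17, Sections 3 and 4]. Let a graph have treewidth at most $k$. Join any two vertices linked by more than $k$ internally disjoint paths; the treewidth remains at most $k$. The new graph has an invariant, log-space computable tree decomposition whose adhesion sets are cliques and whose bags, the *atoms*, have no clique separators. Given an atom and a non-adjacent pair in it, one can compute in log-space a tree decomposition of the atom of bounded width that is invariant given the pair.

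For a bag instance with bag $B$, put $Z_1=B$. For $x\ge2$, let $Z_x$ be the set of neighbours of the stubs of weight at least $x$. Then $|Z_x|=O(\omega/x)$.

**Lemma 6.2.** *Instances whose torsos have bounded treewidth can be compared economically.*

**Proof.** First suppose that there are boundedly many vertices besides the stubs. Try all bijections between them. For each stub, count on both sides the equivalent stubs with corresponding neighbours. For weight $x$, the counters are at most $\omega/x$. By Lemma 6.1, this also handles instances with an invariant decomposition of bounded width.

In general, decompose the torso into atoms, giving the added edges a new colour. By Lemma 6.1, it suffices to treat the bag instance of an atom. If the atom is a clique, it has bounded size. Otherwise let $x$ be largest such that $Z_x$ is not a clique. Then $Z_{x+1}$ has bounded size.

For each bijection between $Z_{x+1}$ and its counterpart, first compare the stubs of weight greater than $x$ by counting. Then remove them, fix a non-adjacent pair in $Z_x$, and try all its images in the counterpart of $Z_x$. Each choice gives invariant decompositions of bounded width. It takes $O(1+\log(\omega/x))$ bits, which is allowed because all remaining stubs have weight at most $x$. ∎

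## 7 Isomorphism of Minor-Free Graphs

We apply Lemma 6.1 to the decompositions of $G$ and $G'$ from Section 5.1. Fix nodes $Y,Y'$ with bags $B,B'$ and bag instances $\Omega,\Omega'$. The graph $\Omega$ is a minor of $G$. Its treewidth and that of its torso bound each other, also after deleting vertices of $B$.

A large mesh in $\Omega-N(Y)$ lifts to $G$, by replacing each stub on it with a path or a tripod in the corresponding child. The tangle of the lifted mesh lives in $Y$ and in no child. So it is the tangle $\sigma$ of $Y$, and the lift is a $\sigma$-mesh.

If $Y$ has no tangle, Lemma 6.2 therefore applies. From now on assume that $Y$ and $Y'$ have tangles $\sigma$ and $\sigma'$.

### 7.1 Candidates

Take an ordered set $A$ of at most $\alpha$ vertices and a region $\mathcal R$ of $J^*$. Give each $v\in B$ a colour $\lambda(v)$ that records the following, as far as the names involved belong to $\mathcal R$:

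- the object $\pi(v)$;
- the names of $v$ as a junction;
- the names of all pairs $(P,c)$, where $P$ is a piece containing $v$, and $c$ is a neighbour of $P$ in $J$ that lies in a child adjacent to $v$.

Let $D$ be the set of vertices of $B$ whose colour is unique.

**Lemma 7.1.** *For the pair $(A,\mathcal R)$ of Lemma 5.3, the treewidth of $\Omega-D$ is bounded.*

**Proof.** Otherwise $\Omega-D$ has a large mesh that also avoids $N(Y)$, $A$, and the stubs of children that meet $A$. Lift it to $G$. By Lemma 5.3(a), part of it lies over $\mathcal R$. Take a vertex $v\in B$ on a row in the middle of this part.

A junction in $B$ with a name in $\mathcal R$ belongs to $D$. So $v$ is not a junction, and it lies in a piece $P$. In the two directions, the row leaves $P$ at two junctions, which for the same reason lie in children. These children are different, since the row meets each child in a path. As $P$ has at most three neighbours in $J$, one of the two children, say $Y_1$, contains only one of them, say $c$.

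We claim that $|N(Y_1)\cap P|\le1$. Take $\tau_1,\tau_2$ for $Y_1$ from Lemma 5.1.

Suppose that $\tau_2$ lives in $P$. The set $Y_1\cup P$ contains $c$, and it is $\sigma$-small if it has few neighbours. By Lemma 5.2, it has more neighbours in $J$ than $P$. By submodularity, $Y_1\cap P$ has fewer neighbours in $J$ than $Y_1$, and it has no additional neighbours in $A$. Since $\tau_2$ lives in $Y_1\cap P$ and $\tau_1$ does not, this contradicts Lemma 5.1.

Hence $\tau_2$ does not live in $P$, and so it lives in $Y_1\setminus(P\cup\{c\})$. The neighbours of this set lie in $(N(Y_1)\setminus P)\cup\{c\}$. By Lemma 5.1 there are at least $|N(Y_1)|$ of them, which proves the claim.

Between $c$ and $v$, the row contains a vertex of $N(Y_1)\cap P$. It is the only vertex whose colour records $(P,c)$. So it belongs to $D$, a contradiction. ∎

Call $(A,\mathcal R)$ *admissible* if $\Omega-D$ satisfies the bound of Lemma 7.1.

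A *flag* consists of a listed cycle, an edge on it, and an end of that edge. By Lemma 4.3, each of the three entries can be changed in at most one way while keeping the other two. These changes connect all flags of $\mathcal R$. Fix one such flag.

On the side of $G'$, choose an ordered set $A'$ with $|A'|=|A|$ and form $J'^*$ for $\sigma'$. List its cycles by Theorem 4.1 with the smaller parameter $r_0$, and choose a flag. There is at most one map $\varphi$ from the flags of $\mathcal R$ that sends the fixed flag to the chosen one and commutes with the three changes. It is found by reachability on pairs of flags.

We call $(A',\varphi)$ a *candidate* if the following conditions hold.

1. The map $\varphi$ induces an injective map on vertices and edges, and it respects which vertices represent blobs. The $i$-th vertex of $A$ has a neighbour in $\pi^{-1}(o)$ if and only if the $i$-th vertex of $A'$ has one in $\pi'^{-1}(\varphi(o))$, for every vertex or edge $o$ of $\mathcal R$.
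2. A set of at most $c_0+1$ junctions named in $\mathcal R$ lies in a $\sigma$-small set with at most $c_0$ neighbours if and only if the corresponding junctions lie in such a $\sigma'$-small set.
3. Some isomorphism $\Omega\to\Omega'$ preserves stubs and weights, maps $N(Y)$ to $N(Y')$, and maps $\lambda$ to the corresponding colouring $\lambda'$. Here $\lambda'$ is defined from $\varphi(\mathcal R)$, with names translated by $\varphi^{-1}$. The oracle is not involved.

For an admissible pair, these conditions can be tested in log-space. For condition 3, delete the uniquely coloured vertices, record their adjacencies in colours, and apply [ES17].

Every isomorphism $G\to G'$ that maps $Y$ to $Y'$ induces a candidate. Indeed, the cycles of $\mathcal R$ are $R$-deep. So are their images, which are therefore listed on the side of $G'$.

### 7.2 Limiting the number of candidates

Let $d$ be a large constant, determined in Lemma 7.3, and let $K'$ be much larger. An *enclosure* is a separation $(L,L')$ of the torso of $\Omega$, of order at most $d$, such that no tangle of order $K'$ of the torso lives in $L\setminus L'$. It *encloses* the subsets of $L$.

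By (M2), the side $L$ of an enclosure has bounded treewidth. Conversely, a separation of order at most $d$ is an enclosure if the treewidth of $L$ is small compared with $K'$.

**Lemma 7.2.** *If $Z$ is enclosed, it has a unique maximal enclosure of minimum order. If $Z$ is not enclosed, then neither is some subset of at most $d+1$ vertices.*

**Proof.** Take two enclosures of $Z$ of minimum order. Their meet has at least that order. By submodularity, their join has at most that order, so it is again such an enclosure.

For the second statement, start with the empty set. Repeatedly add a vertex of $Z$ outside the current maximal enclosure. Each step increases the minimum order. ∎

The maximal enclosure is invariant, and it can be found in log-space by trying all separators.

**Lemma 7.3.** *Let $(A,\mathcal R)$ be the pair of Lemma 5.3, and let $Z_0\subseteq B$ be a set that is not enclosed. Let $\Gamma$ be the group of automorphisms of $\Omega$ that preserve stubs and $N(Y)$ and fix $Z_0$ pointwise. Let $X$ be the set of vertices of $B$ whose orbits have size at most $s=K(t_h+1)$. Then $\pi(X)$ contains an edge of $\mathcal R$ or two vertices of one of its cycles.*

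**Proof.** Suppose not. Each cycle of $\mathcal R$ loses at most one vertex in $\mathcal R-\pi(X)$, and two cycles that share an edge keep a common vertex. So $\mathcal R-\pi(X)$ is connected. The vertices of $V_3$ that $\pi$ sends to its vertices lie in one component $W$ of $G-X$. By Lemma 5.3(a), $W$ meets every $\sigma$-mesh of size $w$.

Since $Z_0$ is not enclosed, $\Omega$ contains large meshes. Since also $N(Y)\subseteq X$, we get $W\subseteq Y$, and we may regard $W$ as a component of $\Omega-X$. The treewidth of $\Omega-W$ is at most a constant $w_1$ that does not depend on $d$ or $K'$.

The component $W$ is not a single stub, since then $Z_0$ would be enclosed. So each stub in $W$ has a neighbour in $B\setminus X$. As stubs have degree less than $K$, every vertex of $W$ has an orbit of size greater than $t_h$.

Let $W^+$ be the union of the images of $W$ under $\Gamma$, and put $H=\Omega-W^+$. Consider a family of disjoint paths in $H$ from $Z_0$ to $N(W^+)$.

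We claim that each orbit meets fewer than $4w_1+8$ of the paths. Otherwise, a balanced separator gives two sets of starting vertices of such paths, each of size greater than $w_1+1$, that are separated in $H$ by at most $w_1+1$ vertices. Their minimum separation closest to the first set is unique, and hence preserved by $\Gamma$. The orbit lies in its separator or strictly on one side. All paths from one of the two sets must then meet the separator, which is impossible.

Suppose the family has more than $h(4w_1+8)$ paths. Then no $h-1$ orbits meet them all. By Menger's theorem, the quotient of $H$ by $\Gamma$ has $h$ disjoint paths from $Z_0$ to $N(W^+)$. Their preimages are disjoint and $\Gamma$-invariant. Each is connected, since it starts with a fixed vertex, and each is adjacent to $W$. Contract them and delete the rest of $H$. We obtain a minor of $G$ in which $h$ vertices are fixed, all other orbits are larger than $t_h$, and $W$ has $h$ neighbours. This contradicts Theorem 2.4.

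Hence at most $h(4w_1+8)$ vertices separate $Z_0$ from $W^+$. Replace the stubs among them by their neighbours. This gives a separation of the torso of order at most $d:=Kh(4w_1+8)$. The side containing $Z_0$ has treewidth at most $K(w_1+1)+d$, because apart from the separator it comes from $H$. So $Z_0$ is enclosed, a contradiction. ∎

**Lemma 7.4.** *If $Z_x$ is not enclosed, then the pair of Lemma 5.3 has $O((\omega/x)^{d+1})$ candidates.*

**Proof.** We first bound the number of choices for $A'$. Fix a near-embedding of $G'$ that captures $\sigma'$. Let $u\in A$ correspond to $u'\in A'$ under a candidate.

Project the mesh and fan of Lemma 5.3(b) to $\mathcal R$ and apply $\varphi$. Expand the result to $G'$ by choosing paths and tripods inside the pieces. By condition 1, this gives a $c_2$-fan from $u'$ to a mesh $M'$.

No cell contains a row of $M'$. Otherwise, by (M1), it would contain junctions from $c_0+1$ different rows. By condition 2, a $\sigma$-small set with at most $c_0$ neighbours would then meet $c_0+1$ rows of the original $\sigma$-mesh, contrary to (M1). By Lemma 3.2(a), $u'$ is therefore an apex of the fixed near-embedding. So there are boundedly many choices for $A'$.

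By Lemma 7.2, take a set $Z_0\subseteq Z_x$ of at most $d+1$ vertices that is not enclosed. The isomorphism in condition 3 maps $Z_0$ into the counterpart of $Z_x$, in one of $O((\omega/x)^{d+1})$ ways. Two such isomorphisms that agree on $Z_0$ differ by an element of $\Gamma$. So there are then at most $s^2$ possibilities for the images of the one or two vertices of $X$ given by Lemma 7.3.

Since $\lambda$ records $\pi$, these images and $A'$ determine $\varphi$ on an edge, or on two vertices of a cycle of $\mathcal R$. By Lemma 4.3, this leaves boundedly many possibilities for $\varphi$ on that cycle. Each determines $\varphi$ on all of $\mathcal R$. ∎

### 7.3 Complexity of the algorithm

**Proof of Theorem 1.1.** By Lemma 6.1, it remains to compare $\Omega$ and $\Omega'$ economically. If $B$ is enclosed, we use Lemma 6.2. Otherwise let $x$ be largest such that $Z_x$ is not enclosed, and let $(L,L')$ be the maximal enclosure of minimum order of $Z_{x+1}$. These objects are invariant. We compute them on both sides and reject if the values of $x$ or the orders differ.

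Among the admissible pairs $(A,\mathcal R)$, choose the first with the fewest candidates. By Lemmas 7.1 and 7.4, it has $O((\omega/x)^{d+1})$ candidates. The pair and the list of candidates can be recomputed in log-space without the oracle.

For each bijection between the separators of the two enclosures, perform two tests, both respecting this bijection and the one prescribed on $N(Y)$.

1. Compare the sides $L$, together with the stubs whose neighbours all lie in $L$, by Lemma 6.2. These include all stubs of weight greater than $x$.
2. For each candidate, compare the sides $L'$ with the remaining stubs, coloured by $\lambda$ and $\lambda'$.

In the second test, check the edges between vertices of $D$ directly. Then delete $D$, record its other adjacencies in colours, and give each stub private coloured copies of its neighbours in $D$. The resulting torso has bounded treewidth, so Lemma 6.2 applies again.

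We accept if, for some bijection, the first test succeeds and the second succeeds for some candidate. In that case the two matches combine to a match of $\Omega$ and $\Omega'$. Conversely, an isomorphism $G\to G'$ that induces a match also induces a bijection and a candidate for which both tests succeed.

During the first test we store $O(1)$ additional bits. During the second we also store the index of the candidate, which takes $O(1+\log(\omega/x))$ bits. All stubs queried in that test have weight at most $x$. The comparison is therefore economical, and Lemma 6.1 gives a log-space algorithm for $G$ and $G'$. ∎

## 8 Conclusion

Isomorphism is in log-space on every proper minor-closed class of graphs, and it is $\mathsf L$-complete on each such class that contains all trees. Canonization in log-space for these classes remains open. Our method does not give it, because the list of cycles in Theorem 4.1 depends on the order of the input.
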